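# Minimax posterior contraction for scalar diffusions at every sampling frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe a scalar diffusion with periodic coefficients at times $0,\Delta,\dots,n\Delta$, assuming only that $\Delta\le 1$ and $n\Delta\to\infty$. We determine the minimax $L^2$ rates for the drift and the diffusion coefficient as functions of $(n,\Delta)$. For an $s$-smooth drift they have a single phase transition, at $n\Delta^{s+3/2}\asymp1$. A fixed prior, independent of $n$, $\Delta$ and $s$, attains both rates simultaneously and without logarithmic loss. We also obtain the exact rate when the diffusion coefficient is known.

## 1. Introduction

Consider
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t$$
on $\mathbb R$, with 1-periodic coefficients. The initial value $X_0\in[0,1)$ has the invariant density $\mu$ of $X \bmod 1$. We observe $X^{(n)}=(X_0,X_\Delta,\dots,X_{n\Delta})$ and write $T=n\Delta$.

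### 1.1 Previous results

Let $b$ be $s$-smooth and, when it is estimated, let $\sigma$ be $(s+1)$-smooth.

* **High frequency, $n\Delta^2\to0$.** The minimax rates are $T^{-s/(2s+1)}$ for $b$ and $n^{-(s+1)/(2s+3)}$ for $\sigma$ (Hoffmann [10]; see also [4]). In the present model, Abraham [1] proved adaptive posterior contraction for $b$ at rate $T^{-s/(2s+1)}(\log T)^{1/2}$. He assumed that $\sigma\in C^2$ is known, that $\|b\|_{C^1}$ has a known bound, and that $n\Delta^2\log(1/\Delta)=O(1)$. Hoffmann and Ray [11] obtained optimal contraction for multidimensional divergence-form diffusions, in which the diffusivity determines the drift.
* **Fixed $\Delta$.** For reflected diffusions the minimax rates are $n^{-s/(2s+5)}$ for $b$ and $n^{-(s+1)/(2s+5)}$ for $\sigma$ (Gobet, Hoffmann and Reiß [9]). For known $\sigma$ the drift rate is $n^{-s/(2s+3)}$ (see [16]). Nickl and Söhl [13] proved posterior contraction. Their explicit priors use the smoothness, lose logarithms, and require $\mu$ to be one derivative smoother than $\sigma$. For higher dimensions see [12].
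* **Both extremes.** Chorowski [3] constructed an estimator of $\sigma\in H^1$ that is optimal both for fixed $T$ and for fixed $\Delta$.

Abraham [1, §3.1] lists two open problems: the intermediate regime, where he found no minimax rates in the literature, and joint estimation of $b$ and $\sigma$ adapting to the sampling regime. Chorowski also asks for joint asymptotics in $(\Delta,T)$. I know of no earlier solution. We solve both problems in the periodic model.

### 1.2 The prior

Use the periodised Meyer wavelet basis [8, §4.3]. Include the constant function in level $0$, so that the span $V_j$ of the levels $l<j$ has dimension $2^j$. Write $f_l$ for the vector, or *block*, of level-$l$ coefficients of $f$, and $|f_l|$ for its Euclidean norm. The Besov ball $B^r(A)\subset B^r_{2,\infty}$ is defined by $|f_l|\le A2^{-lr}$ for all $l$.

Put
$$a=\sigma^2/2,\qquad \alpha=1/a,\qquad u=(b-a')/a .$$
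The stationary flux $J=b\mu-(a\mu)'$ is constant. Let $h=\log\mu+\text{const}$, normalised by $\int_0^1h=J$. Then $(\alpha,h)$ parametrises the model:
$$\mu=\frac{e^h}{\int e^h},\qquad J=\int h,\qquad \beta=\frac J\mu,\qquad u=h'+\alpha\beta,\qquad b=a'+ah'+\beta. \tag{1}$$

Fix $R>2$ and $A>1$. We consider two models.

* **Known $\sigma$,** positive and $C^1$. The parameter is $\vartheta=b$. Put $r=s$ and $\mathcal C_R=\{b\text{ continuous}:\|b\|_\infty\le R\}$.
* **Unknown $\sigma$.** The parameter is $\vartheta=(\alpha,h)\in C^1\times C^1$. Put $r=s+1$ and $\mathcal C_R=\{R^{-1}\le\alpha\le R,\ \|\alpha'\|_\infty\le R,\ \|h\|_{C^1}\le R\}$.

The class $\mathcal F_s$ consists of those $\vartheta\in\mathcal C_{R/2}$ whose components lie in $B^r(A)$. In the second model this is the usual scale $(\sigma,b)\in B^{s+1}_{2,\infty}\times B^s_{2,\infty}$. Zero flux is not assumed.

Under the law $\Pi^\circ$, all blocks of all components are independent. A block of level $l$ is zero with probability $1-e^{-2^l}$. Otherwise it has a uniform direction and an independent standard exponential length. **The prior is $\Pi=\Pi^\circ(\cdot\mid\mathcal C_R)$.** The posterior uses the exact likelihood.

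### 1.3 Results

Define
$$\varepsilon_n^\circ=T^{-\frac s{2s+1}}\vee n^{-\frac s{2s+3}},\qquad
\varepsilon_n^b=T^{-\frac s{2s+1}}\vee (n/\Delta)^{-\frac s{2s+5}},\qquad
\varepsilon_n^\sigma=n^{-\frac{s+1}{2s+3}}\vee (n/\Delta)^{-\frac{s+1}{2s+5}}.$$
In each maximum, the first term dominates exactly when $n\Delta^{s+3/2}\le1$.

**Theorem 1.** Let $\Delta=\Delta_n\in(0,1]$ be any sequence with $n\Delta\to\infty$, and let $M_n\to\infty$ arbitrarily slowly.

(A) If $\sigma$ is known and $s>1/2$, then
$$\sup_{\vartheta_0\in\mathcal F_s}\mathbb E_0\,\Pi\big(\|b-b_0\|_2>M_n\varepsilon^\circ_n\mid X^{(n)}\big)\to0 .$$

(B) If $\sigma$ is unknown and $s>1$, then
$$\sup_{\vartheta_0\in\mathcal F_s}\mathbb E_0\,\Pi\big(\|b-b_0\|_2>M_n\varepsilon^b_n\ \text{ or }\ \|\sigma-\sigma_0\|_2>M_n\varepsilon_n^\sigma\mid X^{(n)}\big)\to0 .$$

**Theorem 2.** Let $(F,\varepsilon_n)$ be $(b,\varepsilon_n^\circ)$ in setting (A), or either of $(b,\varepsilon_n^b)$ and $(\sigma,\varepsilon_n^\sigma)$ in setting (B). For some $c>0$,
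$$\liminf_n\ \inf_{\hat F}\ \sup_{\vartheta\in\mathcal F_s}\mathbb P_\vartheta\big(\|\hat F-F\|_2\ge c\varepsilon_n\big)\ge\tfrac12 .$$

Posterior contraction yields estimators with the same rate [7, Theorem 8.7], so these are the minimax rates. In particular, the continuous-observation rate $T^{-s/(2s+1)}$ is attainable if and only if $n\Delta^{s+3/2}=O(1)$. Corollary 9 also extends Abraham's theorem, for his own sieve priors, to nearly this whole range.

Two restrictions remain. As in [1, 13], the prior uses a known bound, here $R$. In (B) the two smoothness indices are coupled, as in [9, 13].

The proofs rest on an exact description of the information metric. Let $\Theta_Q$ be the convex set of pairs $\theta=(\alpha,u)\in C^1(\mathbb R)\times C(\mathbb R)$ with $Q^{-1}\le\alpha\le Q$ and $|\alpha'|,|u|\le Q$. Let $p=p_\theta(x,y)$ be the transition density over time $\Delta$. For two parameters put
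$$H_x^2=\int(\sqrt p-\sqrt{\tilde p})^2(x,y)\,dy,\qquad \mathrm{KL}_x=\int p\log(p/\tilde p)(x,y)\,dy .$$
For periodic $f$ with Fourier coefficients $\hat f_k$, put $\|f\|_\Delta^2=\sum_k|\hat f_k|^2/(1+4\pi^2k^2\Delta)$.

**Theorem 3.** For 1-periodic $\theta,\tilde\theta\in\Theta_Q$ and $0<\Delta\le1$,
$$\int_0^1H_x^2\,dx\ \asymp\ \int_0^1\mathrm{KL}_x\,dx\ \asymp\ \|\alpha-\tilde\alpha\|_\Delta^2+\Delta\|u-\tilde u\|_\Delta^2,$$
with constants depending only on $Q$.

Contraction in this metric does not by itself give (B), because the component of larger effective dimension determines the joint rate. Section 6 separates the components.

Several ideas are borrowed. Random block scales that remove logarithms come from Gao and Zhou [6]. The martingale argument in Proposition 7 follows Walker [18]. The contour choice in Lemma 4 is a form of Davies' method [5]. The divided differences in Section 3 belong to the theory of double operator integrals [2]; related spectral arguments appear in [9, 13].

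Constants $c,C$, and those in $\lesssim$ and $\asymp$, never depend on $n$, $\Delta$ or $\vartheta_0\in\mathcal F_s$.

## 2. Transition density estimates

The generator is
$$\mathcal Lf=(af')'+uaf'=m^{-1}(amf')',\qquad m=\exp\textstyle\int u.$$
It is self-adjoint in $L^2(\mathbb R,m)$, and $m(x)p(x,y)=m(y)p(y,x)$. The process $X_{\Delta t}/\sqrt\Delta$ has parameter $(\alpha(\sqrt\Delta\,\cdot),\sqrt\Delta\,u(\sqrt\Delta\,\cdot))\in\Theta_Q$. We call this *rescaling*.

Define
$$Sf(x)=\int_0^\infty e^{-t}f(x-\sqrt\Delta t)\,dt,\qquad \mathcal Mf(x)=\frac12\int_{\mathbb R} e^{-|t|}\,|f(x+\sqrt\Delta t)|\,dt,$$
$$\mathcal Wf(x,y)=|Sf(x)|+|Sf(y)|+\mathcal M(Sf)(x).$$
Then $f=Sf+\sqrt\Delta(Sf)'$, and $\|Sf\|_2=\|f\|_\Delta$ for periodic $f$. Also $S(gf)=gSf-\sqrt\Delta S(g'Sf)$, so
$$\|S(gf)\|_p\le\|g\|_{C^1}\|Sf\|_p,\qquad p=2,\infty. \tag{2}$$

Write $\ell=\log p$ and let $D$ denote differentiation in $\theta$. For a direction $\delta=(f,g)\in C_b^1\times C_b$ put $\delta^\Delta=(f,\sqrt\Delta g)$. Let $\xi=|y-x|/\sqrt\Delta$, and let $\mathcal E$ denote a factor $Ce^{C\xi}$. Below, $\mathcal M$ is evaluated at $x$.

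**Lemma 4.** Uniformly over $\theta\in\Theta_Q$, $\Delta\le1$ and $x\ne y$:

(a) $ce^{-C\xi^2}\le\sqrt\Delta\,p\le Ce^{-c\xi^2}$, $\ \sqrt\Delta|\partial_x\ell|\le\mathcal E$, and $\sqrt\Delta|\partial_xD\ell[\delta]|\le\mathcal E\|\delta^\Delta\|_\infty$.

(b) $|D^k\ell[\delta_1,\dots,\delta_k]|\le\mathcal E\prod_i\mathcal M\delta_i^\Delta$ for $k=1,2,3$.

(c) $|D\ell[\delta]|\le\mathcal E\,\mathcal W\delta^\Delta$, and $|D^2\ell[\delta_1,\delta_2]|\le\mathcal E\|S\delta_1^\Delta\|_\infty\|\delta_2^\Delta\|_\infty$.

(d) $|D\ell[(0,f')]-f(y)|\le\mathcal E\,\mathcal Wf$ for $f\in C^1_b$.

(e) If $g$ is also absolutely continuous, then
$$\Big|D\ell[(0,g)]-\tfrac12\int_x^yg\Big|\le\mathcal E\Delta(\mathcal Mg+\mathcal Mg'),$$
$$|D^2\ell[(f,0),(0,g)]|\le\mathcal E\Delta(\mathcal Mf\,\mathcal Mg+\mathcal Mf'\,\mathcal Mg+\mathcal Mf\,\mathcal Mg').$$

*Proof.* For (a)–(d), rescale to $\Delta=1$. Put $\rho(x,y)=|\int_x^y\sqrt\alpha|\asymp|x-y|$.

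*Green's function.* The equation $(\kappa^2-\mathcal L)f=g$ is the system
$$(\partial-\mathsf M)\binom f{af'}=-\binom0g,\qquad \mathsf M=\begin{pmatrix}0&\alpha\\ \kappa^2&-u\end{pmatrix}.$$
Note that $\mathsf M$ is affine in $\theta$. Change basis to the vectors $(1,\pm\kappa/\sqrt\alpha)^\top$. The coefficient matrix becomes $\kappa\sqrt\alpha\,\mathrm{diag}(1,-1)$ plus a fixed matrix times $\alpha'/(2\alpha)-u$. The second term is bounded independently of $\kappa$.

The diagonal system has Green's function $\mathrm{diag}(-1_{x<y},1_{x>y})e^{-\kappa\rho(x,y)}$. For $C_0$ large, the Neumann series for the bounded perturbation converges geometrically in the norm $\sup_{x,y}|\cdot|\,e^{(\Re\kappa-C_0)\rho(x,y)}$. Hence, for $\Re\kappa\ge C_0+1$, the operator $\partial-\mathsf M$ has a Green's function $G$ with
$$|G(x,y)|\le C|\kappa|e^{-(\Re\kappa-C_0)\rho(x,y)}. \tag{3}$$
The entry $G_{12}$ obeys the same bound with $|\kappa|^{-1}$ in place of $|\kappa|$. Off the diagonal, $\partial_xG=\mathsf M(x)G$ and $\partial_yG=-G\mathsf M(y)$. As $x$ crosses $y$, $G$ jumps by the identity.

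The resolvent of $\mathcal L$ has kernel $-G_{12}$, so $\mathcal L$ is sectorial. Deforming the Dunford contour to a parabola gives, for every $\gamma\ge C_0+1$,
$$p(x,y)=-\frac1{\pi i}\int_{\Re\kappa=\gamma}e^{\kappa^2}G_{12}(x,y)\,\kappa\,d\kappa. \tag{4}$$
By the resolvent identity, $D^kG$ is the sum over permutations of the composed kernels $G\,\delta_1\mathsf M\,G\cdots\delta_k\mathsf M\,G$, where $\delta\mathsf M=D\mathsf M[\delta]$. The bound (3) justifies differentiating (4) under the integral.

*A lower bound.* Fix $x,y$ and put $\rho_*=\rho(x,y)$. Then
$$p(x,y)\ge c\,e^{-\rho_*^2/4-C\rho_*}. \tag{5}$$
Indeed, $\int_0^{X}\sqrt\alpha$ solves $dY=\nu(Y)dt+\sqrt2\,dW$ with $\nu$ bounded. By Girsanov's theorem its transition density is the Gaussian density times the Brownian bridge expectation of $\exp(\frac12\int\nu\,dY-\frac14\int\nu^2dt)$. The drift of the bridge has expected absolute value at most $\rho_*+C(1-t)^{-1/2}$. Jensen's inequality gives (5) almost everywhere, and continuity gives it everywhere.

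*Parts (a) and (b).* Take $\gamma=\rho_*/2+C_1$, with $C_1$ so large that
$$|G(z,z')|\le C|\kappa|\exp\big(-\tfrac12\rho_*\rho(z,z')-3|z-z'|\big).$$
Along a chain $x,z_1,\dots,z_k,y$ with $k\le3$, the product of these exponentials is at most $e^{-\rho_*^2/2}\prod_ie^{-|z_i-x|}$. For any fixed $N$,
$$\int_{\Re\kappa=\gamma}|e^{\kappa^2}||\kappa|^N|d\kappa|\le Ce^{\rho_*^2/4+C\rho_*}.$$
This gives the Gaussian upper bound. Together with (5), it gives $|D^kp|\le\mathcal E\,p\prod_i\mathcal M\delta_i$, hence (b). The rest of (a) follows in the same way from $\partial_xG_{12}=\alpha(x)G_{22}$.

*Parts (c) and (d).* For a $C_b^1$ matrix function $\mathsf N$, integration by parts, including the two jumps, gives
$$(G\mathsf N'G)(x,y)=\mathsf N(x)G(x,y)-G(x,y)\mathsf N(y)+(G[\mathsf M,\mathsf N]G)(x,y). \tag{6}$$
Write $\delta\mathsf M=\mathsf N+\mathsf N'$ with $\mathsf N=S\,\delta\mathsf M$. Then (6) and the chain bound give the first estimate in (c). For the second, apply (6) to the factor $G\,\delta_1\mathsf M\,G$ in each term of $D^2G$.

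For (d), take $\mathsf N=-f\,\mathrm{diag}(0,1)$. The first two terms of (6) have $(1,2)$ entry $f(y)G_{12}$, which contributes $f(y)p$ in (4). Moreover
$$[\mathsf M,\mathsf N]=f\mathsf C=(Sf\cdot\mathsf C)'+Sf\cdot(\mathsf C-\mathsf C'),\qquad \mathsf C=\begin{pmatrix}0&-\alpha\\ \kappa^2&0\end{pmatrix}.$$
A second application of (6) proves (d).

*Part (e).* Return to general $\Delta$. For constant coefficients,
$$\ell=\tfrac12\log\frac{\alpha}{4\pi\Delta}-\frac{\alpha(y-x)^2}{4\Delta}+\frac{u(y-x)}2-\frac{\Delta u^2}{4\alpha}.$$
So both left sides in (e) vanish at $\bar\theta=(\alpha(x),0)$ when $f$ and $g$ are constant.

Since $\mathcal M(\theta-\bar\theta)^\Delta\le C\sqrt\Delta$, part (b) shows that replacing $\theta$ by $\bar\theta$ costs at most the stated bounds. Next replace $f$ by the constant $\bar f=\frac12\int e^{-|t|}f(x+\sqrt\Delta t)dt$, and likewise $g$. We have
$$|\bar f|\le\mathcal Mf,\qquad \mathcal M(f-\bar f)\le2\sqrt\Delta\,\mathcal Mf',\qquad \Big|\int_x^y(g-\bar g)\Big|\le2e^\xi\sqrt\Delta\,\mathcal M(g-\bar g).$$
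Applying (b) again finishes the proof. ∎

By (a), for periodic $f$,
$$\int_0^1\!\!\int p\,(\mathcal E\,\mathcal Wf)^2\,dy\,dx\lesssim\|f\|_\Delta^2. \tag{7}$$

## 3. The information metric

### Proof of Theorem 3

Put $\delta=\theta-\tilde\theta$. Since $e^{-z}-1+z\le\frac12z^2\max(1,e^{-z})$,
$$H_x^2\le \mathrm{KL}_x\le\tfrac12\int(p+\tilde p)(\ell-\tilde\ell)^2\,dy .$$
Lemma 4(c), integrated along the segment, gives $|\ell-\tilde\ell|\le\mathcal E\,\mathcal W\delta^\Delta$. The upper bounds follow from (7). We also obtain
$$\sup_xH_x\lesssim\|S\delta^\Delta\|_\infty. \tag{8}$$

For the lower bound, rescale to time $1$ and period $q=\Delta^{-1/2}$. Put $\mathcal H^2=\int_0^qH_x^2dx$. We must show $\|\delta\|_{H^{-1}}\lesssim\mathcal H$ on $\mathbb R/q\mathbb Z$, uniformly in $q\ge 1$.

**Step 1: recovering $u$.** Detailed balance gives $\ell(x,y)-\ell(y,x)=\int_x^yu$. For $|x-y|\le1$ the densities are bounded below, so
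$$\Big|\int_x^y(u-\tilde u)\Big|\lesssim|\sqrt p-\sqrt{\tilde p}|(x,y)+|\sqrt p-\sqrt{\tilde p}|(y,x).$$
Square and integrate over $x\in[0,q]$ and $y-x\in[0,1]$. Since $\int_0^1|e^{i\omega t}-1|^2\omega^{-2}dt\asymp(1+\omega^2)^{-1}$, Parseval's identity gives $\|u-\tilde u\|_{H^{-1}}\lesssim\mathcal H$.

By the upper bound and the triangle inequality, replacing $\tilde u$ by $u$ increases $\mathcal H$ by at most a constant factor. So assume $\tilde u=u$. Both generators are then self-adjoint in the same space $L^2(m)$.

**Step 2: an operator inequality.** Let $P=e^{\mathcal L}$, $\tilde P=e^{\tilde{\mathcal L}}$ and
$$\mathsf B=P-(1-\tilde{\mathcal L})^{-1}(1-\mathcal L)P .$$
Write $\|\mathsf B\|_{\rm per}$ for the Hilbert–Schmidt norm of $\mathsf B1_{[0,q)}$.

After conjugation by $m^{1/2}$, all these operators commute with translation by $q$. In the Floquet decomposition [14, §XIII.16], $\|\cdot\|_{\rm per}^2$ is the average of the squared Hilbert–Schmidt norms of the fibres. The fibres of the two generators are self-adjoint with compact resolvent.

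In one fibre, take eigenvectors $e,\tilde e$ of $-\mathcal L,-\tilde{\mathcal L}$ with eigenvalues $\lambda,\tilde\lambda\ge0$. Then
$$\langle\mathsf Be,\tilde e\rangle=e^{-\lambda}\frac{\tilde\lambda-\lambda}{1+\tilde\lambda}\langle e,\tilde e\rangle,\qquad \langle(P-\tilde P)e,\tilde e\rangle=(e^{-\lambda}-e^{-\tilde\lambda})\langle e,\tilde e\rangle .$$
The first is no larger in modulus than the second, because
$$\frac{e^{-\lambda}-e^{-\tilde\lambda}}{\tilde\lambda-\lambda}=\int_0^1e^{-(1-t)\lambda-t\tilde\lambda}dt\ge\frac{e^{-\lambda}}{1+\tilde\lambda}.$$
Summing over both eigenbases and averaging over the fibres gives
$$\|\mathsf B\|_{\rm per}^2\le\|P-\tilde P\|_{\rm per}^2=\int_0^q\!\!\int(p-\tilde p)^2(x,y)\frac{m(x)}{m(y)}\,dy\,dx\lesssim\mathcal H^2. \tag{9}$$
The last step uses $(p+\tilde p)(x,y)m(x)/m(y)=(p+\tilde p)(y,x)\le C$.

**Step 3: recovering $a$ locally.** Fix $x_0$, normalise $m(x_0)=1$, and put $I=(x_0-1,x_0+1)$. Define $\phi_1,\phi_2$, vanishing at $x_0$, by
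$$am\phi_1'=1,\qquad (am\phi_2')(x)=\int_{x_0}^xm .$$
They grow at most exponentially, and $\mathcal L\phi_1=0$, $\mathcal L\phi_2=1$. By Itô's formula, $(P\phi_i)'=\phi_i'$.

Put $\chi_i=\phi_i1_{[x_0-M,x_0+M]}$ and $v_i=am(P\chi_i)'$. By Lemma 4(a), $v_i\to am\phi_i'$ uniformly on $I$ as $M\to\infty$, uniformly in $\theta$ and $x_0$. Let $\zeta_*$ be the translate to $I$ of a fixed smooth probability density supported in $(-1,1)$. Since $\int\zeta_*'\int_{x_0}^{\cdot}m=-\int\zeta_*m$, we can fix $M=M(Q)$ so that
$$v_1\ge\tfrac12\ \text{ on }I,\qquad \Big|\int\zeta_*'v_2/v_1\Big|\ge c .$$
Also $v_i'=m\mathcal LP\chi_i$ and $\|\mathcal LP\|\le1$, so $\|v_i\|_{H^1(I)}\le C$.

Let $f=(\tilde a-a)/a=(\alpha-\tilde\alpha)/\tilde\alpha$ and $\nu(x_0)=\|\mathsf B1_{[x_0-M,x_0+M]}\|_{HS}$. For $\zeta\in H_0^2(I)$,
$$\Big|\int fv_i\zeta'\Big|=\big|\langle\mathsf B\chi_i,(1-\tilde{\mathcal L})\zeta\rangle_m\big|\lesssim\nu(x_0)\|\zeta'\|_{H^1}. \tag{10}$$
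Given $\varphi\in H_0^1(I)$, set
$$g_2=\zeta_*'\,\frac{\int\varphi/v_1}{\int\zeta_*'v_2/v_1},\qquad g_1=\frac{\varphi-v_2g_2}{v_1}.$$
Both lie in $H_0^1(I)$, have mean zero, and have norm $\lesssim\|\varphi\|_{H^1}$. Since $\varphi=v_1g_1+v_2g_2$, (10) gives $|\int f\varphi|\lesssim\nu(x_0)\|\varphi\|_{H^1}$.

Finally, let $\varphi\in H^1(\mathbb R/q\mathbb Z)$. Apply the last bound to $\varphi\zeta_*$ and integrate over $x_0\in[0,q]$. Since $\int_0^q\nu^2=2M\|\mathsf B\|_{\rm per}^2$, Cauchy–Schwarz and (9) give $\|f\|_{H^{-1}}\lesssim\mathcal H$. Multiplication by $\tilde\alpha$ is bounded on $H^{-1}$, which finishes the proof. ∎

### Wavelet form

We use the following standard properties of Meyer wavelets [8].

* Level $l\ge1$ has Fourier support in $2^l/3\le|k|\le2^{l+2}/3$.
* A function of level $l$ has sup norm $\lesssim2^{l/2}\max_k|f_{lk}|$. Differentiating it costs a factor $C2^l$. For $l\ge1$, taking its mean-zero primitive gains a factor $C2^{-l}$.
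* The projection $\mathsf P_j$ onto $V_j$ has kernel bounded by $C2^j(1+2^j\,\mathrm{dist}(x,y))^{-3}$.

Give the blocks the weights
$$w_l=\frac{\sqrt\Delta}{1+2^l\sqrt\Delta}\ \text{ for }b,\qquad w_l=\frac1{1+2^l\sqrt\Delta}\ \text{ for }\alpha,\qquad w_l=\frac{2^l\sqrt\Delta}{1+2^l\sqrt\Delta}\ \text{ for }h.$$
Summing over all blocks of $\vartheta$, define
$$\|\vartheta\|_w^2=\sum w_l^2|\vartheta_l|^2,\qquad\|\vartheta\|_{w,\infty}=\sum w_l2^{l/2}\max_k|\vartheta_{lk}| .$$

**Lemma 5.** Let $\vartheta,\tilde\vartheta\in\mathcal C_{3R}$ correspond to $\theta,\tilde\theta$, and put $\delta=\theta-\tilde\theta$. Then
$$\|\delta^\Delta\|_\Delta\asymp\|\vartheta-\tilde\vartheta\|_w,\qquad\|S\delta^\Delta\|_\infty\lesssim\|\vartheta-\tilde\vartheta\|_{w,\infty}.$$
The map $x\mapsto H_x$ has Lipschitz constant at most $C\Delta^{-1/2}$, and at most $C$ if $\alpha=\tilde\alpha$.

*Proof.* For known $\sigma$ we have $\delta u=\alpha\,\delta b$, so the norm bounds follow from (2) and the wavelet properties.

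For unknown $\sigma$, put
$$d_p=\|S\delta\alpha\|_p+\sqrt\Delta\,(\|S\delta h'\|_p+|\delta J|).$$
The wavelet properties and $\sqrt\Delta Sf'=f-Sf$ give $d_2\asymp\|\vartheta-\tilde\vartheta\|_w$ and $d_\infty\lesssim\|\vartheta-\tilde\vartheta\|_{w,\infty}$. By Poincaré's inequality,
$$\|\delta\beta\|_p\lesssim\|\delta h\|_p\lesssim\|S\delta h'\|_p+|\delta J|.$$
Since $\delta u=\delta h'+\beta\,\delta\alpha+\tilde\alpha\,\delta\beta$, (2) gives $\|S\delta^\Delta\|_p\lesssim d_p$.

Conversely, put $\epsilon=\|\delta\alpha\|_\Delta+\|\delta u\|_\Delta$. From $\mu'=u\mu-J\alpha$,
$$\delta\mu'-u\,\delta\mu+\alpha\,\delta J=\tilde\mu\,\delta u-\tilde J\,\delta\alpha .$$
By (2) the right side has $H^{-1}$ norm $\lesssim\epsilon$. Write it as $c_1+F'$, with $\int F=0$ and $|c_1|+\|F\|_2\lesssim\epsilon$. Then $z=\delta\mu-F$ has mean zero, so it vanishes somewhere, and
$$z'-uz=c_1+uF-\alpha\,\delta J.$$
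Integrate from a zero of $z$, using the integrating factor. Over a full period this gives $|\delta J|\lesssim\epsilon$, and then $\|z\|_\infty\lesssim\epsilon$. Hence $\|\delta\beta\|_2\lesssim\epsilon$ and $\|\delta h'\|_\Delta\lesssim\epsilon$, so $d_2\lesssim\|\delta^\Delta\|_\Delta$.

Finally, Lemma 4(a,b) bounds the $L^2(dy)$ norm of $\partial_x(\sqrt p-\sqrt{\tilde p})$ by $C\Delta^{-1/2}\|\delta^\Delta\|_\infty$. This gives the Lipschitz bounds. ∎

## 4. The design

Write $x_i=X_{i\Delta}$ and $\xi_i=|x_i-x_{i-1}|/\sqrt\Delta$. Sums over $i$ run from $1$ to $n$. The next lemma allows $T$ to grow arbitrarily slowly.

**Lemma 6.** Fix $C_1$. There is an event $\Omega$, with $\mathbb P_0(\Omega)\to1$ uniformly, on which the following hold for all periodic $g$.

(i) $\sum g(x_{i-1})^2\ge cn\|g\|_2^2-Cn^{-1}(\log n)^4\,\mathrm{Lip}(g)^2$.

(ii) $\sum e^{C_1\xi_i}(\mathcal Mg)(x_{i-1})^2\le Cn\|g\|_2^2$.

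(iii) $|X_T-X_0|\le CT$ and $\max_i\xi_i\le(\log n)^{2/3}$.

*Proof.* Part (iii) follows from the boundedness of the coefficients and Lemma 4(a).

Let $\Lambda_t$ be the occupation density of $X\bmod1$ on $[0,t]$. Brownian local time at time $1$ has a supremum with all moments. With positive probability it is bounded below on any given compact interval [15, Chapters VI and XI]. Transfer these facts by the change of variable used for (5) and Girsanov's theorem, whose density has uniformly bounded moments of every positive and negative order. Uniformly in the starting point,
$$\mathbb E\sup\Lambda_1^2\le C,\qquad\mathbb P(\inf\Lambda_1\ge c)\ge c.$$
Add the contributions of unit time intervals and apply Chebyshev's inequality for martingales. With probability $1-O(1/T)$,
$$\inf\Lambda_{T/2}\ge cT,\qquad\sup\Lambda_T\le CT. \tag{11}$$
For an arc $I$ of the circle, let $I^+$ be its closed $\sqrt\Delta$-neighbourhood.

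(i) Partition the circle into equal arcs $I$ of length $\lambda\asymp(\log n)^2/n$. For large $n$, $\lambda\le\sqrt\Delta$. Let $\tau_1$ be the hitting time of $I^+$, and let $\tau_{k+1}$ be its first hitting time from $\tau_k+2\Delta$ onwards. On (11), at least $k_0\asymp n\sqrt\Delta$ of these times precede $T/2$.

The Gaussian lower bound also holds, by rescaling, for times in $[\Delta,2\Delta]$. So the observation made in $[\tau_k+\Delta,\tau_k+2\Delta)$ falls in $I$ with conditional probability at least $c\lambda/\sqrt\Delta$. By Chernoff's bound, the first $k_0$ trials give at least $cn\lambda$ observations in $I$, except with probability $e^{-c(\log n)^2}$. Take a union bound over $I$. Then use, for $x\in I$,
$$g(x)^2\ge(2\lambda)^{-1}\int_Ig^2-\lambda^2\,\mathrm{Lip}(g)^2.$$

(ii) Now use equal arcs $I$ of length $\asymp\sqrt\Delta$. Consider the successive steps $i$ with $x_{i-1}\in I$, continuing beyond $T$. During such a step, the time spent in $I^+$ is at most $\Delta$ and has conditional mean at least $c\Delta$. The variable $e^{C_1\xi_i}$ has bounded conditional second moment.

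Let $k_1=\lceil C_2n\sqrt\Delta\rceil$. By Chebyshev's inequality, except with probability $C/k_1$, the first $k_1$ such steps spend time at least $ck_1\Delta/2$ in $I^+$ and have $\sum e^{C_1\xi_i}\le Ck_1$. For $C_2$ large, (11) then forces fewer than $k_1$ such steps to occur by time $T$. The union bound over $I$ costs $O(1/T)$.

Finally, $(\mathcal Mg)^2\le\mathcal M(g^2)$. The latter function varies by a bounded factor on each arc and has integral $\|g\|_2^2$. ∎

We also need a Hoeffding bound. If $|z|\le B$ and $z(x+1,y+1)=z(x,y)$, then
$$\mathbb P_0\Big(\Big|\sum z(x_{i-1},x_i)-n\mathbb E_0z\Big|>CB\sqrt{nt/\Delta}\Big)\le2e^{-t}. \tag{12}$$
Indeed, the time-one density on the circle is bounded below, so $X\bmod 1$ mixes exponentially fast in total variation. Reveal the observations in groups of $\lceil1/\Delta\rceil$. The resulting Doob martingale has $O(T)$ increments, each at most $CB/\Delta$, and Azuma's inequality applies.

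## 5. Contraction in the information metric

Put $L_n(\vartheta)=\prod_i(p_\vartheta/p_{\vartheta_0})(x_{i-1},x_i)$. The omitted factor $\mu(X_0)/\mu_0(X_0)$ is bounded above and below. It changes posterior probabilities by at most a constant factor.

We allow *submodels*, in which some blocks are frozen at their true values and the remaining *free* blocks have law $\Pi^\circ$. Let $\dim\vartheta$ be the smallest $2^j\ge2$ such that all free blocks of level at least $j$ vanish. Then
$$\Pi^\circ(\dim\vartheta>t)\le Ce^{-ct}. \tag{13}$$
Define
$$N(\vartheta)=\dim\vartheta+n\|\vartheta-\vartheta_0\|_w^2 .$$

**Proposition 7.** There is $c_0>0$ such that, in every submodel,
$$\mathbb E_0\Big[1_\Omega\Big(\int_{\mathcal C_{2R}\cap\{N\ge t\}}e^{c_0N}L_n\,d\Pi^\circ\Big)^{1/2}\Big]\le Ce^{-ct}$$
for $t\ge C(\log n)^4$. If $\alpha$ is known or frozen, the bound holds for $t\ge C$. The only property of the prior used is (13).

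*Proof.* It suffices to treat the shell $\{t\le N<2t\}$ without the factor $e^{c_0N}$. We can then choose $c_0$ small and sum over dyadic shells.

We choose small constants $\tau$ and then $\epsilon$. Since $\mathbb E_0L_n=1$, the part of the shell with $\dim\vartheta>\epsilon t$ contributes at most $Ce^{-c\epsilon t}$.

On the rest, $t/2\le n\|\vartheta-\vartheta_0\|_w^2\le2t$. Let $d$ be the largest power of two not exceeding $\epsilon t$. The weighted free coefficients lie in a Euclidean ball of radius $\sqrt{2t/n}$ and dimension at most $2d$. By comparing volumes, this ball meets at most $(C/\tau)^{2d}$ cubes of a grid of side $\tau\sqrt{t/(nd)}$. Each resulting cell has $\|\cdot\|_{w,\infty}$-diameter at most $C\tau\sqrt{t/n}$.

Fix a cell, a point $\vartheta_1$ in it, and the normalised prior $\nu$ on it. Then
$$\int L_n\,d\nu=\prod_i\frac{\bar p_i(x_i)}{p_{\vartheta_0}(x_{i-1},x_i)},$$
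where $\bar p_i$ is a predictable mixture of the densities $p_\vartheta(x_{i-1},\cdot)$ over the cell. Let $\bar H_i$ be its Hellinger distance from $p_{\vartheta_0}(x_{i-1},\cdot)$. By convexity, (8) and Lemma 5,
$$\bar H_i^2\ge\tfrac12H_{x_{i-1}}^2(\vartheta_1,\vartheta_0)-C\tau^2t/n .$$
Apply Lemma 6(i) to $x\mapsto H_x$, and use Theorem 3 and Lemma 5. For $\tau$ small and $t$ in the stated range, this gives $\sum\bar H_i^2\ge c_1t$ on $\Omega$, with $c_1$ independent of $\epsilon$.

The square root of the $i$th factor in the product has conditional mean $1-\bar H_i^2/2$. Hence $(\int L_nd\nu)^{1/2}\exp(\frac12\sum\bar H_i^2)$ has expectation at most one. Each cell therefore contributes at most $e^{-c_1t/2}$. Choose $\epsilon$ so that $(C/\tau)^{2\epsilon}\le e^{c_1/4}$, and sum over the cells. ∎

For the denominator of the posterior, suppose that $n\|\vartheta-\vartheta_0\|_w^2\le CK'$ on a set $\mathcal B\subset\mathcal C_{2R}$, where $K'\ge1$. Then
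$$\mathbb P_0\Big(\int_{\mathcal B}L_n\,d\Pi^\circ<\Pi^\circ(\mathcal B)e^{-tK'}\Big)\le C/t. \tag{14}$$
To see this, let $Y$ be the logarithm of the average of $L_n$ over $\mathcal B$. Jensen's inequality, Theorem 3 and Lemma 5 give $\mathbb E_0Y\ge-CK'$. Also $\mathbb E_0Y_+\le\mathbb E_0e^Y=1$. Now apply Markov's inequality to $Y_-$.

**Lemma 8.** For a component $f_0\in B^r(A)$, let
$$\mathcal B_j(f_0)=\{f\in V_j:\ |f_l-f_{0,l}|\le2^{-jr}4^{l-j}\text{ for }l<j\}.$$
The constraint at level $l<j$ has probability at least $e^{-C2^l(j-l)}$, and $\Pi^\circ(\mathcal B_j(f_0))\ge e^{-C2^j}$. On this set, $\|f-f_0\|_w\lesssim w_j2^{-jr}$, and $\|f-f_0\|_{C^k}\lesssim2^{-j(r-k-1/2)}$ for integers $0\le k<r-1/2$.

*Proof.* A nonzero block of dimension $d$ has density $e^{-|v|}/(d\,\omega_d|v|^{d-1})$, where $\omega_d$ is the volume of the unit ball. Put $\lambda=2^{-jr}4^{l-j}$. On the ball of radius $\lambda$ about $f_{0,l}$ we have $|v|\le\rho:=(A+1)2^{-lr}$. So this ball has prior probability at least
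$$e^{-2^l}e^{-\rho}(\rho/d)(\lambda/\rho)^d\ge e^{-C2^l(j-l)}.$$
The levels $l\ge j$ all vanish with probability at least $c$. The norm bounds are geometric sums, using $\frac12\le w_{l+1}/w_l\le1$ for $b$ and $\alpha$, and $1\le w_{l+1}/w_l\le2$ for $h$. ∎

Define the effective dimensions
$$K=n^{\frac1{2s+3}},\qquad K_b=K_h=K\wedge T^{\frac1{2s+1}},\qquad K_\alpha=K\wedge(n/\Delta)^{\frac1{2s+5}}.$$
Here $K_b$ refers to the model with known $\sigma$. Then
$$\varepsilon_n^\circ=K_b^{-s},\qquad\varepsilon^b_n=(K_\alpha\wedge K_h)^{-s},\qquad\varepsilon_n^\sigma=K_\alpha^{-s-1}.$$
Substituting the weights shows that, for each component $f$,
$$nw_j^24^{-jr}\lesssim2^j\ \text{ if }2^j\ge K_f,\qquad nw_j^24^{-jr}\asymp2^j\ \text{ if }2^j\asymp K_f. \tag{15}$$

Let $N(f)$ be $N$ computed from the blocks of $f$ alone. Then
$$N(f)\le MK_f\ \Longrightarrow\ \|f-f_0\|_{H^k}\le C_MK_f^{\,k-r} \tag{16}$$
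for $(f,k)=(b,0),(\alpha,0),(\alpha,1),(h,1)$. Indeed, split the series at $2^j\asymp MK_f$, with $2^j\ge\dim f$. Below this level, use (15) and the fact that $2^{lk}/w_l$ increases. Above it, only the tail of $f_0$ remains.

### Proof of Theorem 1(A)

Take $2^j\asymp K_b$. For large $n$, Lemma 8 gives $\mathcal B_j(b_0)\subset\mathcal C_R$. By Lemma 8, (14) and (15), the denominator of the posterior is at least $e^{-(C+t)K_b}$ with probability at least $1-C/t$.

By Proposition 7 and Markov's inequality, the numerator for $\{N\ge MK_b\}$ is at most $e^{-cMK_b}$ with probability tending to one. Choose $t$ large, then $M$ large, and apply (16). ∎

The same argument applies with unknown $\sigma$, using $\mathcal B_j(\alpha_0)\times\mathcal B_j(h_0)$ and $2^j\asymp K\gg(\log n)^4$. It gives
$$\lim_{M_1\to\infty}\limsup_n\sup_{\vartheta_0\in\mathcal F_s}\mathbb E_0\,\Pi\big(N(\vartheta)>M_1K\mid X^{(n)}\big)=0. \tag{17}$$

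**Corollary 9.** Theorem 1A of [1] remains true when its sampling condition is replaced by $n\Delta^{s+3/2}(\log T)^{2s+1}=O(1)$.

*Proof.* The priors there are supported on a bounded set of drifts and satisfy (13). For $2^j\asymp T^{1/(2s+1)}$, they give mass at least $e^{-C2^j\log T}$ to $\{\|b-b_0\|_2\le C2^{-js}\}$. Use (14) with $K'=2^j$ and $t=\log T$, and then Proposition 7. The posterior concentrates on $N\le M2^j\log T$ for a fixed $M$.

The sampling condition says that $\sqrt\Delta\,2^j\log T=O(1)$, so $w_l\asymp\sqrt\Delta$ whenever $2^l\le M2^j\log T$. Hence $\|b-b_0\|_2^2\lesssim2^j(\log T)/T$. ∎

## 6. Unknown diffusion coefficient

By (17), the component with $K_f=K$ already has the optimal rate. Put $K_*=K_\alpha\wedge K_h$. We split the blocks as $\vartheta=(\psi,\eta)$ and prove that the posterior concentrates on $N(\psi)\lesssim K_*$.

**Case H: $K\sqrt\Delta\le1$.** Here $K_\alpha=K$ and $K_*=K_h=T^{1/(2s+1)}$. Take $\psi=h$ and $\eta=\alpha$.

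**Case L: $K\sqrt\Delta>1$.** Here $K_h=K$ and $K_*=K_\alpha=(n/\Delta)^{1/(2s+5)}$. Put $k=K_*\sqrt\Delta$ and $K_1=K_*/\sqrt k$. Then
$$k\ge1,\qquad K/K_*=k^{2/(2s+3)}\le k,\qquad K_1\sqrt\Delta=\sqrt k. \tag{18}$$
With $j_1=\lceil\log_2K_1\rceil$, take $\psi=(\alpha,\mathsf P_{j_1}h)$ and $\eta=h-\mathsf P_{j_1}h$.

Fix a large $M_1$. Constants may now depend on $M_1$, except those of Proposition 7. Put
$$\Psi=\{\psi:N(\psi)\le M_1K,\ (\psi,\eta_0)\in\mathcal C_{2R}\},\qquad \mathsf H=\{\eta:N(\eta)\le M_1K\}.$$
In both cases, the weights of the blocks of $\eta$ with $2^l\le M_1K$ are bounded below. Since $\sqrt{K/n}=K^{-s-1}$, splitting the series as for (16) gives, on $\mathsf H$,
$$\|\eta-\eta_0\|_2\lesssim K^{-s-1},\qquad\|\eta-\eta_0\|_{H^1}\lesssim K^{-s},\qquad\|\eta-\eta_0\|_{C^1}\lesssim K^{1/2-s}. \tag{19}$$
Thus, for large $n$,
$$\mathcal C_R\cap\{N\le M_1K\}\subset\Psi\times\mathsf H\subset\mathcal C_{3R}.$$

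Define the interaction $Z$ by
$$L_n(\psi,\eta)=L_n(\psi,\eta_0)\,L_n(\psi_0,\eta)\,e^{Z(\psi,\eta)} .$$

**Proposition 10.** With probability tending to one, uniformly in $\vartheta_0$,
$$|Z(\psi,\eta)|\le c_0N(\psi)+CK_*\qquad\text{for all }(\psi,\eta)\in\Psi\times\mathsf H .$$

*Proof.* Consider the parameters $(\psi_0+t_1(\psi-\psi_0),\ \eta_0+t_2(\eta-\eta_0))\in\mathcal C_{3R}$, and write $\partial_i=\partial/\partial t_i$. Then
$$Z=\sum z(x_{i-1},x_i),\qquad z=\int_0^1\!\!\int_0^1\partial_1\partial_2\ell\,dt_1dt_2,$$
$$\partial_1\partial_2\ell=D^2\ell[\partial_1\theta,\partial_2\theta]+D\ell[\partial_1\partial_2\theta]. \tag{20}$$
By (1), the derivative of $\beta$ in the $h$-direction $g$ is $\mu^{-1}\int g-\beta(g-\int\mu g)$.

**Case H.** Put $g=h-h_0$ and $f=\alpha-\alpha_0$. Then
$$\partial_1\theta=(0,g'+\alpha\partial_1\beta),\qquad\partial_2\theta=(f,0)+(0,\beta f),\qquad\partial_1\partial_2\theta=(0,f\partial_1\beta),$$
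and $\|\partial_1\beta\|_{H^1}\lesssim\|g\|_{H^1}$.

In (20), use Lemma 4(b) for the term containing $(0,\beta f)$, and Lemma 4(e) for the other two. The integrals in (e) telescope to $\frac12\int_{X_0}^{X_T}f\partial_1\beta$, which is $O(T\|f\|_2\|g\|_{H^1})$ by Lemma 6(iii).

Every remaining term is bounded by an expression $\mathcal E\Delta\,\mathcal Mf_1\,\mathcal Mf_2$, possibly with $f_2=1$. By Cauchy–Schwarz and Lemma 6(ii), its sum over $i$ is $O(T\|f_1\|_2\|f_2\|_2)$. Since $H^1$ is an algebra, on $\Omega$ we obtain
$$|Z|\lesssim T\big(\|f\|_{H^1}\|g\|_{H^1}+\|f\|_2\|g\|_{H^2}\big).$$
Now $\dim h\le M_1K\le M_1\Delta^{-1/2}$ and $s>1$, so
$$\|g\|_{H^1}+K^{-1}\|g\|_{H^2}\lesssim\Delta^{-1/2}\|g\|_w+K^{-s}.$$
Combining this with (19) and $TK^{-2s}\le TK_*^{-2s}=K_*$ gives $|Z|\lesssim\sqrt{K_*N(\psi)}+K_*$. The claim follows.

**Case L.** Write $\psi-\psi_0=(\delta\alpha,g)$ and $f=\eta-\eta_0$. Thus $g\in V_{j_1}$ and $f\perp V_{j_1}$. Put
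$$d=\|\psi-\psi_0\|_w,\qquad d_\infty=\|\psi-\psi_0\|_{w,\infty},\qquad B=\sqrt\Delta\,K^{1/2-s}d_\infty .$$

*Step 1: a pointwise bound.* Lemma 5 gives $\|(\partial_1\theta)^\Delta\|_\Delta\lesssim d$ and $\|S(\partial_1\theta)^\Delta\|_\infty\lesssim d_\infty$. Also
$$\partial_2\theta=(0,f'+\alpha\partial_2\beta),\qquad\partial_1\partial_2\theta=(0,\ \delta\alpha\,\partial_2\beta+\alpha\,\partial_1\partial_2\beta).$$
Here $\|\partial_2\beta\|_{C^1}\lesssim\|f\|_{C^1}$, and
$$\|\partial_1\partial_2\beta\|_\infty\lesssim\|g\|_\infty\|f\|_\infty\lesssim\Delta^{-1/2}d_\infty\,K_1^{-1}\|f'\|_\infty\le d_\infty\|f'\|_\infty .$$
By (2), (19), (20) and Lemma 4(c),
$$|\partial_1\partial_2\ell|\le\mathcal EB. \tag{21}$$

*Step 2: the scores are nearly orthogonal.* Let $\mathbb E_t$ denote expectation of a function of $(X_0,X_\Delta)$ under the interpolated parameter. Let $P$ be its transition operator. Differentiating $\int p\,dy=1$ twice gives
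$$\mathbb E_t\,\partial_1\partial_2\ell=-\mathbb E_t[\partial_1\ell\,\partial_2\ell].$$

Since $\int f=0$, we have $\partial_2\beta=-\beta(f-\int\mu f)$. So $\|\alpha\partial_2\beta\|_\Delta\lesssim\|f\|_\Delta$ by (2). Lemma 4(c,d) and (7) now give
$$\mathbb E_t(\partial_1\ell)^2\lesssim d^2,\qquad\mathbb E_t\big(\partial_2\ell-f(X_\Delta)\big)^2\lesssim\|f\|_\Delta^2\lesssim\frac{\|f\|_2^2}{K_1^2\Delta}. \tag{22}$$

Next differentiate the stationarity identity $\int\mu(Pf-f)=0$ in $t_1$. With $\bar g=g-\int\mu g\in V_{j_1}$, we have $\partial_1\mu=\mu\bar g$, and so
$$\mathbb E_t[\partial_1\ell\;f(X_\Delta)]=\int\mu\bar gf-\int\mu f\,\hat P\bar g. \tag{23}$$
Here $\hat P$ is the adjoint of $P$ in $L^2(\mu)$. It is the transition operator for the parameter $(\alpha,h'-\alpha\beta)$, so Lemma 4 applies to it.

Because $\mu$ is Lipschitz, the kernel bound for $\mathsf P_{j_1}$ and Schur's test give $\|[\mathsf P_{j_1},\mu]\|_{2\to2}\lesssim K_1^{-1}$. Hence the first term of (23) is $O(K_1^{-1}\|g\|_2\|f\|_2)$.

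For the second term, write $(\hat Pg)'(x)=\int\partial_x\hat p(x,y)(g(y)-g(x))\,dy$. The identity $g=Sg+\sqrt\Delta Sg'$ gives
$$\|g(\cdot+\sqrt\Delta v)-g\|_2\le(2+|v|)\sqrt\Delta\|g'\|_\Delta .$$
By Lemma 4(a), therefore,
$$\|\mu\hat P\bar g\|_{H^1}\lesssim\|g\|_2+\|g'\|_\Delta\lesssim\Delta^{-1/2}d.$$
Also $\|f\|_{H^{-1}}\lesssim K_1^{-1}\|f\|_2$. Combining these bounds with (18), (19), (22) and (23) gives
$$n|\mathbb E_t\,\partial_1\partial_2\ell|\lesssim\frac{n\,d\,\|f\|_2}{K_1\sqrt\Delta}\lesssim\sqrt{N(\psi)K/k}\le\sqrt{N(\psi)K_*}. \tag{24}$$

*Step 3: change of measure.* Compare the laws of $(X_0,X_\Delta)$ under $\mathbb E_t$ and $\mathbb E_0$. Their Hellinger distance is at most
$$C\|\mu-\mu_0\|_2+C\Big(\int_0^1 H_x^2\,dx\Big)^{1/2}\lesssim\sqrt{K/T}.$$
This uses Theorem 3, Lemma 5, and $w_l\ge\sqrt\Delta/2$ for the blocks of $h$. By (21), (24) and Cauchy–Schwarz,
$$n|\mathbb E_0z|\lesssim\sqrt{N(\psi)K_*}+B\sqrt{nK/\Delta}. \tag{25}$$

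*Step 4: fluctuations.* The coefficients of the elements of $\Psi\times\mathsf H$ form a bounded set in dimension $O(K)$. Choose an $n^{-10}$-net of this set with $e^{O(K\log n)}$ points.

At each net point, apply (12) to $z\,1\{\xi\le(\log n)^{2/3}\}$ with $t=CK\log n$. By (21) this function is bounded by $n^{o(1)}B$. The truncation does not alter the sum on $\Omega$. It changes $n\mathbb E_0z$ by $o(B)$, by the Gaussian upper bound.

By Lemma 4(b), passing to the nearest net point changes $z$ by at most $\mathcal En^{-9}$. It changes $B\sqrt{nK/\Delta}$ by $O(n^{-8})$. Thus, with probability tending to one, throughout $\Psi\times\mathsf H$,
$$|Z-n\mathbb E_0z|\le n^{o(1)}B\sqrt{nK/\Delta}+1. \tag{26}$$

*Step 5: conclusion.* We have $B\sqrt{nK/\Delta}=K^{1-s}\sqrt n\,d_\infty$. Split the sum defining $d_\infty$ at the smallest $j$ with $2^j\ge\dim\psi\vee K_*$. The lower levels contribute $O(2^{j/2}d)$. The higher levels contain only the tail of $\alpha_0$, and contribute $O(2^{j/2}w_j2^{-jr})=O(2^j/\sqrt n)$ by (15). Therefore
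$$\sqrt n\,d_\infty\lesssim N(\psi)+K_*.$$
Since $s>1$, we have $n^{o(1)}K^{1-s}\to0$. So (25) and (26) give
$$|Z|\le C\sqrt{N(\psi)K_*}+o(1)\big(N(\psi)+K_*\big)+1,$$
which proves the claim. ∎

### Proof of Theorem 1(B)

We first construct a set $\mathcal B$ of values of $\psi$ with
$$\Pi^\circ(\mathcal B)\ge e^{-CK_*},\qquad\sup_{\mathcal B}N(\psi)\le CK_*,\qquad\sup_{\mathcal B}\|\psi-\psi_0\|_{C^1}\to0, \tag{27}$$
where $C$ does not depend on $M_1$. Put $j_*=\lceil\log_2K_*\rceil$ and $j_0=\lceil\log_2K\rceil$.

In Case H, take $\mathcal B=\mathcal B_{j_*}(h_0)$ and apply Lemma 8 and (15).

In Case L, require $\alpha\in\mathcal B_{j_*}(\alpha_0)$, and constrain the blocks $h_l$, $l<j_1$, as in $\mathcal B_{j_0}(h_0)$. These blocks contribute $O(K(K_1/K)^4)=O(K_*)$ to $n\|\psi-\psi_0\|_w^2$. By Lemma 8 and (18), their negative log prior probability is at most
$$CK_1\big(1+\log(K/K_1)\big)\lesssim K_*k^{-1/2}(1+\log k)\lesssim K_* .$$
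This proves (27). For $M_1$ and $n$ large, (19) and (27) give $\mathcal B\subset\Psi$ and $\mathcal B\times\mathsf H\subset\mathcal C_R$.

Now restrict the denominator of the posterior to $\mathcal B\times\mathsf H$ and apply Proposition 10. Under $\Pi^\circ$, the variables $\psi$ and $\eta$ are independent, so the factor $\int_{\mathsf H}L_n(\psi_0,\eta)\,d\Pi^\circ(\eta)$ cancels. With probability tending to one,
$$\Pi\big(N(\vartheta)\le M_1K,\ N(\psi)\ge M_2K_*\mid X^{(n)}\big)\le e^{CK_*}\,\frac{\int_{\Psi\cap\{N\ge M_2K_*\}}e^{c_0N(\psi)}L_n(\psi,\eta_0)\,d\Pi^\circ(\psi)}{\int_{\mathcal B}L_n(\psi,\eta_0)\,d\Pi^\circ(\psi)} .$$

Proposition 7 applies to the numerator. In Case H, $\alpha$ is frozen. In Case L, $K_*\ge n^{1/(2s+5)}\gg(\log n)^4$. So the numerator is at most $e^{-cM_2K_*}$ with probability tending to one. By (14) and (27), the denominator is at least $e^{-(C+t)K_*}$ with probability at least $1-C/t$.

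Choose $M_1$, then $t$, then $M_2$ large, and use (17). Outside a set of arbitrarily small expected posterior mass, we have $N(\alpha)\lesssim K_\alpha$ and $N(h)\lesssim K_h$. Finally, (1) gives, on $\mathcal C_R$,
$$\|\sigma-\sigma_0\|_2\lesssim\|\alpha-\alpha_0\|_2,\qquad\|b-b_0\|_2\lesssim\|\alpha-\alpha_0\|_{H^1}+\|h-h_0\|_{H^1}.$$
The result follows from (16). ∎

## 7. Proof of Theorem 2

Start from $b=0$ if $\sigma$ is known, and from $(\alpha,h)=(1,0)$ otherwise. Choose one component $f$ and a level $j$ with $2^j\asymp K_f$. Perturb that component by
$$\epsilon\,2^{-j(r+1/2)}\sum_k\omega_ke_{jk},\qquad\omega\in\{0,1\}^{2^j},$$
where the $e_{jk}$ are the wavelets of level $j$. For small $\epsilon$ and large $n$, all these parameters lie in $\mathcal F_s$.

By Theorem 3, Lemma 5 and (15), the Kullback–Leibler divergence between any two of the laws of $X^{(n)}$ is at most $C+C\epsilon^22^j$. The first term accounts for $X_0$.

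The Varshamov–Gilbert lemma provides $e^{c2^j}$ vectors $\omega$ at pairwise Hamming distance at least $2^j/8$. For $\epsilon$ small, Fano's inequality shows that every test among them has maximal error probability at least $1/2$ for large $n$ [17, Chapter 2]. The perturbations are separated by $c\epsilon2^{-jr}$ in $L^2$, and their derivatives by $c\epsilon2^{-j(r-1)}$.

* For $f=b$, this gives the lower bound $K_b^{-s}=\varepsilon_n^\circ$.
* For $f=h$, we have $\alpha=1$ and $J=0$, so $b=h'$. This gives the lower bound $K_h^{-s}$ for $b$.
* For $f=\alpha$, we have $\sigma=\sqrt{2/\alpha}$, which gives the lower bound $K_\alpha^{-s-1}=\varepsilon_n^\sigma$. Also $b=-\alpha'/\alpha^2$, so $\|b-\tilde b\|_2\ge c\|\alpha'-\tilde\alpha'\|_2-C\|\alpha-\tilde\alpha\|_2$. This gives the lower bound $K_\alpha^{-s}$ for $b$.

The larger of the last two bounds for $b$ is $\varepsilon_n^b$. ∎
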